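\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\def\ZZ{\mathbf Z}\def\QQ{\mathbf Q}\def\FF{\mathbf F}
\def\TT{\mathbf T}\def\UU{\mathbf U}
\def\cO{\mathcal O}\def\cK{\mathcal K}\def\cJ{\mathcal J}
\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cV{\mathcal V}
\def\fN{\mathfrak N}\def\fm{\mathfrak m}\def\bh{\mathbf h}
\def\Hh{\widehat H^0}\def\tv{\widetilde v}
\def\dn{\downarrow}\def\up{\uparrow}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corr}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{subsection}

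\title{Lattices in the algebraic vectors of the cohomology of $U(n)$ arithmetic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For definite unitary groups of any rank, we compute the lattice that completed cohomology induces on algebraic vectors, for a family of weights beyond the Fontaine--Laffaille range. The answer is read off from the Wach module of the local Galois representation. For $U(3)$ and $p$ unramified, the family contains all $1$-deep $p$-restricted weights. The level away from $p$ and the local residual representation are arbitrary. The global residual representation need only be absolutely irreducible, since the proof does not use the Taylor--Wiles method.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and the main results}

This paper concerns integral local-global compatibility at $p$. Let $r$ be a Galois representation arising from a definite unitary group. The $r$-part of completed cohomology contains a locally algebraic type and induces a lattice on it. The $p$-adic Langlands program predicts that this lattice depends only on the restrictions of $r$ at the places dividing $p$.

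For generic tame types of $\GL_2$ over an unramified field, this is a conjecture of Breuil \cite{Bre}. It was proved in \cite{EGS} and extended to Hodge--Tate weights that are small relative to $p$ in \cite{Chan}. For $\GL_3(\QQ_p)$, Le \cite{Le} treated two cases, tame principal series types and algebraic representations in the upper alcove, assuming that the local residual representation is irreducible. The first case was extended to all generic tame types of $\GL_3$ over unramified fields in \cite{LLHLM20,LLHLM24}. All these works assume Taylor--Wiles hypotheses, and those on $\GL_3$ also assume that the level is minimal in a suitable sense. We know of no extension of the second case, which is our subject.

Let $n\ge3$. Let $F/F^+$ be a CM extension with $F^+\ne\QQ$ in which the places above $p$ split, and let $\UU$ be the unitary group of a totally definite Hermitian space of dimension $n$. Let $S$ be a nonempty set of places $v|p$ of $F^+$ that are unramified over $p$. For $v\in S$ choose $\tv|v$, identify $\UU(F_v^+)$ with $\GL_n(F_{\tv})$, and put $\cK=\prod_{v\in S}\GL_n(\cO_{F_{\tv}})$. Let $E/\QQ_p$ be a large finite extension with ring of integers $\cO$, and let $\cJ$ be the set of embeddings $F_{\tv}\to E$ for $v\in S$. Let $\Hh$ be the integral completed cohomology at $S$, with any level and weight away from $S$ (see \S\ref{aut}). For $r:G_F\to\GL_n(\cO)$, let $\Hh[\lambda]$ be the corresponding Hecke eigenspace.

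A \emph{Hodge type} is a set of integers $h=\{h_1>\dots>h_n\}$. It is \emph{$d$-deep} if no $h_a-h_b$ with $a\neq b$ is congruent mod $p$ to an integer in $[-d,d]$. We consider the following condition.
\begin{itemize}
\item[{\bf(H)}] $h$ is $1$-deep, and $h_1-h_i<p$ and $h_i-h_n<p$ for some $i\in\{2,n-1\}$.
\end{itemize}
Let $V(h)$ be the algebraic representation attached to $h$, and let $W^0(h)\subset W(h)$ be its Weyl and dual Weyl lattices. When $n=3$, {\bf(H)} says that $h$ is $1$-deep and that $V(h)$ has $p$-restricted highest weight. For $\bh=(h_j)_{j\in\cJ}$, put $V(\bh)=\bigotimes_jV(h_j)$.

A lattice $\rho$ in a crystalline representation has, at each embedding $j$, an integral Hodge filtration defined by its Wach module. Let $\alpha_j(\rho)$ be the length of the torsion in the associated graded module, normalized so that $\cO/p$ has length $1$ (see \S\ref{theta}).

\begin{thm}\label{main}
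Suppose that $\overline r$ is absolutely irreducible and that $r$ is crystalline at the places $\tv$, $v\in S$, with Hodge--Tate weights $\bh$, where every $h_j$ satisfies {\bf(H)}. Put $\alpha_j=\alpha_j(r|_{G_{F_{\tv}}})$ for each embedding $j$ of $F_{\tv}$. Then for every nonzero $\cK$-map $\iota:V(\bh)\to\Hh[\lambda]\otimes_\cO E$, the lattice $\iota^{-1}(\Hh)$ is homothetic to
\[\bigotimes_{j\in\cJ}\bigl(W^0(h_j)+p^{\alpha_j}W(h_j)\bigr).\]
\end{thm}

Over $\QQ_p$ we can also leave the $p$-restricted range.

\begin{thm}\label{main2}
Suppose that $\overline r$ is absolutely irreducible, $S=\{v\}$, and $F_{\tv}=\QQ_p$. Suppose that $\rho=r|_{G_{F_{\tv}}}$ is crystalline of $3$-deep Hodge type $h$, that $h_1-h_n<2p$, and that all but one of the $h_a$ lie in an interval of length less than $p$. Then for every nonzero $\iota$ as above, the homothety class of $\iota^{-1}(\Hh)$ depends only on $\rho$ $($see Theorem \ref{formula} for the formula$)$.
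\end{thm}

For $n=3$ the last condition on $h$ is automatic, so Theorem \ref{main2} covers all $3$-deep weights with $h_1-h_3<2p$.

The crystalline case of \cite[Theorem 1.1.1]{Le} concerns $n=3$, $p$ totally split, and $h=\{c+p+1,b+1,a-p+1\}$ with $a-b>6$, $b-c>6$, and $a-c<p-5$. For these weights Theorem \ref{main} needs only $a-b\ge2$, $b-c\ge2$, and $a-c\le p-2$. It also removes the local irreducibility of $\overline r$, the Taylor--Wiles conditions, and all conditions on ramification away from $p$. Where both theorems apply, comparing them shows that $\alpha_j$ is the valuation of the normalized Frobenius trace used in \cite{Le}. We also find the modular Serre weights in $V(\bh)$ and show that they have equal multiplicities (Corollary \ref{weights}).

We do not prove locality for arbitrary weights. Our argument uses that the Weyl modules considered have length at most two.

\subsection{Methods and an overview of the paper}

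As in \cite{EGS,Le}, we apply an exact functor $M$, built from automorphic forms, to inclusions of lattices. Here $M$ is not patched. In \S\ref{sec:lattice} we place $h$ between two other Hodge types $h^\dn$ and $h^\up$, so that $W/W^0$ occurs in the reduction of $V(h^\dn)$ and $W^0/pW$ occurs in the reduction of $V(h^\up)$. For $n=3$, the weight attached to $h^\up$ is not $p$-restricted.

In \S\ref{sec:wach} we show that a family of crystalline representations of these three Hodge types has a free Wach module. From it we extract functions $y$ and $z$ such that $y=0$ in weight $h^\dn$, $z=0$ in weight $h^\up$, and $yz=p$ in weight $h$. In \S\ref{sec:global} we apply this to a Hecke algebra acting in all three weights. We obtain $yM(W)\subset M(W^0)$ and $zM(W^0)\subset pM(W)$, and these force $M(W^0)=yM(W)$.

The use of an equation $yz=p$ to describe lattices comes from \cite{EGS}. Lemma \ref{maximal} is an analogue of the uniqueness of Kisin modules with generic descent data in \cite{LLHLM18}. Torsion in the graded pieces of the integral Hodge filtration, and its control by the eigenvalues of a Sen operator mod $p$, have been studied for Breuil--Kisin modules by Gee and Kisin and in \cite{Liu,GL}. We use no results from those works.

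\subsection{Notation}

The prime $p$ is odd. (A $1$-deep Hodge type exists only if $p\ge2n$.) Let $\varpi$ be a uniformizer of $E$ and $k_E$ its residue field. We normalize $\val(p)=1$, and $p^\alpha$ denotes any element of $E$ of valuation $\alpha$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. Our statements are insensitive to enlarging $E$.

Put $\eta=(n-1,\dots,1,0)$. We define $V(h)$ to be the \emph{dual} of the irreducible representation of $\GL_n$ over $\QQ_p$ of highest weight $h-\eta$. The lattices $W^0(h)\subset W(h)$ are scaled to have the same highest weight space. The image $L(h)$ of $W^0(h)/p\to W(h)/p$ is simple. We often extend scalars from $\ZZ_p$ to $\cO$ without comment. In a tensor product over $\cJ$, the group $\cK$ acts on the $j$th factor through $j$. The entries of $h_j$ are written $h_{j,a}$.

\section{Lattices in algebraic representations}\label{sec:lattice}

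\subsection{Chains of Weyl modules}

Given integers $m_1<\dots<m_n<m_1+p$, define for $1\le s\le n$
\[h^+(s)=\{m_s\}\cup\{m_i-p:i\ne s\},\qquad h^-(s)=\{m_s-p\}\cup\{m_i:i\ne s\}.\]
We call each of the two sequences a \emph{chain}. The members of a chain have the same residues mod $p$ and the same sum, and they lie in $[m_1-p,m_n]$. For $h=h^\pm(s)$, put $h^\dn=h^\pm(s\mp1)$ and $h^\up=h^\pm(s\pm1)$ whenever these are defined.

\begin{lem}\label{chain}
Let $h$ be $1$-deep with $h_1-h_n>p$. If $h$ satisfies {\bf(H)}, then $h=h^\pm(s)$ for some chain and some $1<s<n$. If $h_1-h_2>p$ and $h_1-h_n<2p$, then $h=h^+(n)$ for some chain. In both cases $m_n-m_1\le p-2$.
\end{lem}
\begin{proof}
If $h_1-h_2<p$ and $h_2-h_n<p$, or if we are in the second case, take the $m_i$ to be $h_1,h_2+p,\dots,h_n+p$ in increasing order, with the sign $+$. Otherwise take $h_1,\dots,h_{n-1},h_n+p$, with the sign $-$. The last assertion follows from $1$-deepness.
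\end{proof}

For each such $h$ we fix this chain. If $h_1-h_n<p$, then $W^0(h)=W(h)$.

\begin{prop}\label{jantzen}
Let $h$ belong to a chain. If $h^\dn$ is defined, then
\[W(h)/W^0(h)\cong L(h^\dn),\qquad W^0(h)/pW(h)\cong L(h).\]
In particular, if $h^\up$ is defined, then $L(h)$ is a quotient of $W(h^\up)$.
\end{prop}
\begin{proof}
Duality exchanges Weyl and dual Weyl lattices, and $h\mapsto-h$ exchanges the two kinds of chain. So it suffices to treat the representations of highest weight $h^+(s)-\eta$. Let $\chi_s$ be the character of such a representation, $W_s^0\subset W_s$ its two lattices, and $L_s$ the corresponding simple module. Put $L_0=0$.

The character $\kappa_s$ of the finite module $W_s/W^0_s$ is given by Jantzen's sum formula \cite[II.8.19]{Jan}. All differences of entries of $h^+(s)$ are less than $2p$, and those exceeding $p$ come from the pairs $(m_s,m_i-p)$ with $i<s$. The associated reflection replaces this pair by $(m_i,m_s-p)$. Reordering the result into $h^+(i)$ takes $s-1-i$ transpositions. Hence
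\[\kappa_s=\sum_{i<s}(-1)^{s-1-i}\chi_i,\]
so that $\kappa_1=0$ and $\kappa_{s+1}=\chi_s-\kappa_s$. If $\kappa_s=\ch L_{s-1}$, then $W_s/W_s^0\cong L_{s-1}$. Thus $pW_s\subset W_s^0$, with quotient $L_s$, and $\kappa_{s+1}=\ch L_s$. We conclude by induction.
\end{proof}

\subsection{Lattices with irreducible cosocle}\label{cosocles}

The next lemma is as in \cite[\S4.1]{EGS}.

\begin{lem}\label{sum}
Let $V$ be a continuous $\cK$-representation over $E$ whose reduction has distinct absolutely irreducible Jordan--H\"older factors. For each factor $\sigma$, let $W_\sigma$ be a lattice with cosocle $\sigma$. Then every $\cK$-stable lattice $X\subset V$ equals $\sum_\sigma c_\sigma W_\sigma$, where $c_\sigma\in E^\times$ has least valuation subject to $c_\sigma W_\sigma\subset X$.
\end{lem}
\begin{proof}
Let $P_\sigma$ be a projective envelope of $\sigma$ over $\cO[\![\cK]\!]$. It surjects onto $W_\sigma$, and $\Hom_\cK(P_\sigma,X)$ has rank one. So the images of the maps $P_\sigma\to X$ are multiples of $W_\sigma$. As $\sigma$ varies, these images generate $X$.
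\end{proof}

Suppose that every $h_j$ satisfies {\bf(H)}, and let $\cJ_0=\{j:h_{j,1}-h_{j,n}>p\}$. For $J\subset\cJ_0$, define
\[W_J=\bigotimes_{j\in J}W(h_j)\otimes\bigotimes_{j\notin J}W^0(h_j),\qquad
\sigma_J=\bigotimes_{j\in J}L(h_j^\dn)\otimes\bigotimes_{j\notin J}L(h_j)\]
over $\cO$ and $k_E$, respectively. The highest weights here are $p$-restricted. By Steinberg's theorem, the $\sigma_J$ are absolutely irreducible and pairwise nonisomorphic. They are the Jordan--H\"older factors of the reduction of $V(\bh)$.

\begin{prop}\label{cosocle}
The $\cK$-cosocle of $W_J$ is $\sigma_J$.
\end{prop}
\begin{proof}
Let $j\in\cJ_0$, and let $Y$ be the reduction of $W(h_j)$ or $W^0(h_j)$. It is a nonsplit extension of $\SL_n$-modules. It remains nonsplit over the first Frobenius kernel. Indeed, its two factors are nonisomorphic simple modules for that kernel, so a splitting would be unique and hence $\SL_n$-stable.

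Tensor $Y$ with simple $p$-restricted modules at the other embeddings. If $j$ belongs to a place of degree $f$, the result restricts on $\SL_n(\FF_{p^f})$ to a sum of copies of $Y\otimes L^{(1)}$. Here $L^{(1)}$ is the Frobenius twist of a simple $p^{f-1}$-restricted module. By the first paragraph, $Y\otimes L^{(1)}$ is a nonsplit extension of simple $p^f$-restricted $\SL_n$-modules. For such simple modules, restriction from $\Ext^1_{\SL_n}$ to $\Ext^1_{\SL_n(\FF_{p^f})}$ is injective \cite[Proposition 2.7]{And}. So the tensor product is nonsplit over $\cK$.

Now $\sigma_J$ is a quotient of $W_J$. If $J'\ne J$, choose $j$ in the symmetric difference. Then $\sigma_{J'}$ is the submodule in one of the above nonsplit extensions, and that extension is a subquotient of $W_J/\varpi$. By multiplicity one, a surjection $W_J\to\sigma_{J'}$ would split it.
\end{proof}

Next suppose that $\cK=\GL_n(\ZZ_p)$ and that $h=h^+(n)$ is $3$-deep. Let $\varepsilon_1,\dots,\varepsilon_n$ be the standard basis of $\ZZ^n$, and put
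\[g^b=(h_1-p,h_2,\dots,h_n)+\varepsilon_b\qquad(1\le b\le n).\]
These Hodge types are $2$-deep, and $g^b-\eta$ is in the lowest alcove. By Steinberg's tensor product theorem,
\[W^0(h)/pW(h)=L(h)\cong\bigoplus_bL(g^b)\]
as $\cK$-representations. Let $W^{(b)}\subset W^0(h)$ be the preimage of $L(g^b)$.

\begin{prop}\label{cosocle2}
The $\cK$-cosocles of $W(h)$ and $W^{(b)}$ are $L(h^\dn)$ and $L(g^b)$, respectively.
\end{prop}
\begin{proof}
Write $\Delta_\nu$, $\nabla_\nu$, and $L_\nu$ for the Weyl, dual Weyl, and simple $\SL_n$-modules of highest weight $\nu$ in characteristic $p$. Put $\kappa=h-\eta$ and $\mu=g^b-\eta$. We claim that $\Hom_{\SL_n(\FF_p)}(L_\mu,\Delta_\kappa)=0$.

The induction of the trivial module from $\SL_n(\FF_p)$ to $\SL_n$ has a filtration with factors $\nabla_\nu\otimes(\Delta_\nu^*)^{(1)}$, for $\nu$ dominant \cite[\S2]{BNP}. If the claim fails, there is therefore a nonzero $\SL_n$-map
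\[L_\mu\otimes\Delta_\nu^{(1)}\to\Delta_\kappa\otimes\nabla_\nu\]
for some $\nu$. Its source has simple cosocle $L_{\mu+p\nu}$, so $\mu+p\nu\le\kappa+\nu$. Pairing with the highest coroot gives $(p-1)(\nu_1-\nu_n)\le p+1$. Thus $\nu$ is zero or minuscule. Then $L_\mu\otimes\nabla_\nu^*\otimes\Delta_\nu^{(1)}$ is a direct sum of modules $L_{\mu'+p\nu}$ with $\mu'$ in the lowest alcove. None of these is the socle $L_{h^\dn-\eta}$ of $\Delta_\kappa$, whose highest weight is $p$-restricted and outside the lowest alcove. This proves the claim.

Dualizing, we see that $W(h)$ has cosocle $L(h^\dn)$. By contravariant duality, $W^0(h)/p$ has $\cK$-socle $L(h^\dn)$. A simple quotient of $W^{(b)}$ that kills $pW(h)$ is $L(g^b)$. Any other simple quotient is $L(h^\dn)$ and kills $pW^0(h)$. It would split the submodule $W^{(b)}/pW^0(h)$ of $W^0(h)/p$, which is impossible.
\end{proof}

\section{Wach modules}\label{sec:wach}

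In this section $K/\QQ_p$ is unramified of degree $f$.

\subsection{The operator $\theta$}\label{theta}

Let $\Gamma=\mathrm{Gal}(K(\mu_{p^\infty})/K)$ and $\varphi$ act on $\ZZ_p[\![\pi]\!]$ as usual, and let $\gamma\in\Gamma$ satisfy $\epsilon(\gamma)=1+p$. Put
\[q=\sum_{a\in\FF_p}(1+\pi)^{[a]},\qquad u=q-p.\]
These are unit multiples of $\varphi(\pi)/\pi$ and $\pi^{p-1}$, respectively. The invariants of the torsion subgroup of $\Gamma$ form the ring $\ZZ_p[\![u]\!]$. We replace all Wach modules and \'etale $(\varphi,\Gamma)$-modules by their invariants under this subgroup, which loses no information.

Thus a \emph{Wach module} is a finite free $\cO_K[\![u]\!]$-module $N$ with a continuous semilinear action of $\gamma^{\ZZ_p}$ that is trivial on $N/uN$, and an equivariant isomorphism $\varphi^*N[1/q]\cong N[1/q]$. We use the following results of Berger \cite[\S\S II--III]{Ber}.

\begin{itemize}
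\item[(W1)] The \'etale $(\varphi,\Gamma)$-module of a lattice $T$ in a crystalline $G_K$-representation is generated by a unique Wach module $N(T)$ of the same rank. It is functorial in $T$.
\end{itemize}
If $T$ is an $\cO$-module, then $N(T)=\bigoplus_{j\in\ZZ/f}N_j$ with $N_j$ free over $\cO[\![u]\!]$. We number the summands and the embeddings $K\to E$ so that $\Lambda_j:=\varphi^*N_{j-1}$ lies in $N_j[1/q]$ and its position there is governed by the Hodge--Tate weights $h_{j,a}$ at $j$. The $q$-adic completion of $\cO[\![u]\!][1/p]$ is $E[\![t]\!]$, for a uniformizer $t$ with $\gamma(t)=(1+p)t$. The comparison of $N(T)$ with $D_{\mathrm{cris}}$ in \cite{Ber} gives, after completion at $q$:
\begin{itemize}
\item[(W2)] $\Lambda_j\otimes E[\![t]\!]$ has a $\gamma$-invariant basis $(e_a)$ such that $(t^{-h_{j,a}}e_a)$ is a basis of $N_j\otimes E[\![t]\!]$.
\end{itemize}
In particular, if the weights at $j$ lie in $[a,b]$, then $q^bN_j\subset\Lambda_j\subset q^aN_j$.

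Let $\Fil^k$ be the image of $\Lambda_j\cap q^kN_j$ in $\Lambda_j/q\Lambda_j$. We define
\[\alpha_j(T)=\val(\varpi)\sum_k\operatorname{length}_\cO\,(\Fil^k/\Fil^{k+1})_{\mathrm{tors}}.\]

Put $\theta=(\gamma-1)/u$. We have $\theta(ax)=\gamma(a)\theta(x)+\theta(a)x$, $\gamma(q)/q\in1+u\ZZ_p[\![u]\!]$, and $u\mid\varphi(u)$. Hence $\theta$ preserves $q^kN_j$ and $q^k\Lambda_j$ for all $k\in\ZZ$. Put
\[c_k=\frac{1-(1+p)^k}{p},\]
so that $c_k\equiv-k\pmod p$, $c_0=0$, and $\val(c_p)=1$. Since $u\equiv-p\pmod q$, (W2) gives
\begin{equation}\label{spec}
\begin{gathered}
\theta=c_k\ \text{ on }q^k\Lambda_j/q^{k+1}\Lambda_j,\\
\theta\text{ has eigenvalues }c_{k-h_{j,a}}\equiv h_{j,a}-k\ \text{ on }q^kN_j/q^{k+1}N_j.
\end{gathered}
\end{equation}

\subsection{Wach modules in families}

Modulo $p$ we have $q=u$ and $\varphi(u)=u^p$. Fix $1$-deep Hodge types $h_j$ and integers $a_j\le h_{j,n}$. Let $\fN=\bigoplus\fN_j$ be a $k_E[\![u]\!]$-lattice in the \'etale $(\varphi,\Gamma)$-module of a $k_E$-representation. We call $\fN$ \emph{admissible} if
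\begin{itemize}
\item $\theta(\fN)\subset\fN$ and $\varphi^*\fN_{j-1}\subset u^{a_j}\fN_j$ for all $j$, and
\item the eigenvalues of $\theta$ on $\fN_j/u\fN_j$ are among the residues of the $h_{j,a}$.
\end{itemize}
We call an admissible lattice \emph{maximal} if no other admissible lattice contains it.

Sums of admissible lattices are admissible, so a maximal lattice contains all admissible ones. The intersection of an admissible lattice with an \'etale submodule is admissible, and so is its image in an \'etale quotient. Hence an admissible lattice that is an extension of maximal lattices is maximal.

\begin{lem}\label{maximal}
Let $\rho$ be a crystalline lattice of Hodge types $(h_j)$. Suppose that $H_j:=h_{j,1}-a_j\le2p-2$ for all $j$, with strict inequality for some $j$. Then $\overline N=N(\rho)/\varpi$ is maximal.
\end{lem}
\begin{proof}
It is admissible by (\ref{spec}). Let $\fN\supset\overline N$ be admissible, and let $\nu_j\ge0$ be least with $\fN_j\subset u^{-\nu_j}\overline N_j$. Then
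\[\varphi^*\fN_{j-1}\subset u^{a_j-\nu_j}\overline N_j\subset u^{-H_j-\nu_j}\varphi^*\overline N_{j-1},\]
so $p\nu_{j-1}\le\nu_j+H_j$. Hence all $\nu_j\le2$. If $\nu_{j-1}=2$, then $\nu_j=2$ and $H_j=2p-2$. This propagates to all $j$, contrary to our hypothesis.

If $\nu_j=1$, we get a nonzero $\theta$-equivariant map $\fN_j/u\fN_j\to u^{-1}\overline N_j/\overline N_j$. By (\ref{spec}), $h_{j,b}\equiv h_{j,a}+1\pmod p$ for some $a,b$. This contradicts $1$-deepness.
\end{proof}

By a \emph{family} we mean a pair $(R,T)$ of the following kind. The ring $R$ is a finite flat local $\cO$-algebra with $R[1/p]$ a product of copies of $E$. The module $T$ is free of rank $n$ over $R$, with a continuous $R$-linear $G_K$-action, and $T_x=T\otimes_{R,x}\cO$ is crystalline for every point $x:R\to\cO$.

\begin{prop}\label{free}
Let $(R,T)$ be a family. Suppose that for each $j$ the Hodge types of the $T_x$ at $j$ are $1$-deep, have the same residues mod $p$ and the same sum, and lie in one interval $[a_j,a_j+2p-2]$. Suppose that some point $x_0$ has Hodge types $(h_j)$ with $h_{j,1}-h_{j,n}<2p-2$ for all $j$. Then each $N(T)_j$ is free of rank $n$ over $R[\![u]\!]$, and $N(T)\otimes_{R,x}\cO=N(T_x)$ for all $x$.
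\end{prop}
\begin{proof}
If the conclusion holds for the $R$-linear dual of $T$, then it holds for $T$: take the $R[\![u]\!]$-linear dual of the Wach module and use uniqueness. The type $h_0$ omits an endpoint of its interval, so we may assume that it omits the upper one. Then $\overline N=N(T_{x_0})/\varpi$ is maximal by Lemma \ref{maximal}.

For any $x$, the lattice $N(T_x)/\varpi$ is admissible and lies in the \'etale module of $T/\fm_RT$. It is therefore contained in $\overline N$, say with colength $\delta_j$ at $j$. For both lattices, the determinant of $\varphi$ at $j$ has $u$-adic valuation $\sum_ah_{j,a}$. Hence $\delta_j=p\delta_{j-1}$ for all $j$, and so
\begin{equation}\label{same}
N(T_x)/\varpi=\overline N\quad\text{for all }x.
\end{equation}

Enumerate the points as $x_1,\dots,x_l$, and put $I_i=\bigcap_{k\le i}\ker x_k$. Then $I_0=R$, $I_l=0$, and $I_{i-1}/I_i$ is free of rank one over $\cO$, with $R$ acting through $x_i$. Multiplication by a generator identifies $T_{x_i}$ with $I_{i-1}T/I_iT$. All the lattices $N(I_iT)/\varpi$ are admissible. We show by descending induction that they are maximal and that
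\begin{equation}\label{exact}
0\to N(I_iT)\to N(I_{i-1}T)\to N(T_{x_i})\to0
\end{equation}
is exact.

Suppose that $N(I_iT)/\varpi$ is maximal. It injects into $N(I_{i-1}T)/\varpi$, as one sees on \'etale modules. The saturation of its image is admissible, so the image is saturated. It follows that $N(I_{i-1}T)/N(I_iT)$ is free. This quotient is then a Wach module for $T_{x_i}$, and (\ref{exact}) follows from uniqueness. By (\ref{same}), $N(I_{i-1}T)/\varpi$ is an extension of maximal lattices, so it is maximal.

In particular $N(T)\to\overline N$ is surjective. Lift a basis of $\overline N_j$ to obtain a map $R[\![u]\!]^n\to N(T)_j$. By (\ref{same}), the lifts give a basis of $N(T_x)_j$ for every $x$. Our map respects the filtrations defined by the $I_i$, and by (\ref{exact}) it is an isomorphism on graded pieces.
\end{proof}

\subsection{A factorization of $p$}\label{factor}

Let $(R,T)$ be as in Proposition \ref{free}. Fix $j$ and write $N=N(T)_j$ and $\Lambda=\Lambda_j$. An inclusion between two of the lattices $q^kN$, $q^k\Lambda$ stays injective modulo $\fm_R$. Its cokernel is therefore finite free over $R$, compatibly with base change.

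A finite $R$-module $A$ with an endomorphism $\theta$ is the direct sum of a part $A^\circ$ on which $\theta$ is topologically nilpotent and a part on which $\theta$ is invertible. The functor $A\mapsto A^\circ$ is exact and commutes with base change. We apply it to our lattices by working modulo $q^BN$ for a large $B$. Put
\[\cN_k=(q^kN)^\circ,\qquad\cL_k=(q^{pk}\Lambda)^\circ.\]
By (\ref{spec}) we have the following.
\begin{itemize}
\item $\cN_k/\cN_{k+1}$ is free of rank one if $k$ is congruent mod $p$ to a Hodge--Tate weight at $j$, and is zero otherwise.
\item $(q^k\Lambda)^\circ=\cL_{\lceil k/p\rceil}$, and $\theta$ acts by $c_{pk}$ on $\cL_k/\cL_{k+1}\cong q^{pk}\Lambda/q^{pk+1}\Lambda$.
\end{itemize}

\begin{prop}\label{yz}
Suppose that the Hodge types at $j$ of all points lie in one chain, and let $h=h^\pm(s)$ be a member of it. Then there are $y,z\in R$ with the following values at a point $x$, according to its Hodge type at $j$:
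\begin{enumerate}
\item $y(x)=0$ if the type is $h^\dn$;
\item $z(x)=0$ if the type is $h^\up$;
\item $y(x)z(x)=p$ and $\val y(x)=\alpha_j(T_x)$ if the type is $h$.
\end{enumerate}
\end{prop}
\begin{proof}
All weights lie in $[m_1-p,m_1+p-1]$, so $q^p\Lambda\subset q^{m_1}N\subset q^{1-p}\Lambda$. These inclusions and their multiples by $q^p$ give
\[\cL_0\supset\cN_{m_1}\supset\cL_1\supset\cN_{m_1+p}\supset\cL_2.\]
Put
\[\cV=\cN_{m_1}/\cN_{m_1+p},\qquad\cV_i=\cN_{m_i}/\cN_{m_1+p},\qquad P=\cL_1/\cN_{m_1+p}.\]
Then $\cV$ has an $R$-basis $b_1,\dots,b_n$ with $\cV_i=\langle b_i,\dots,b_n\rangle$. Both $P$ and $\cV/P$ are free. The operator $\theta$ acts by $c:=c_p$ on $P$ and by $0$ on $\cV/P$.

We describe these objects at a point $x$ after inverting $p$. The $c_k$ are distinct, so $\theta$ has an eigenvector $t_k\in t^k(1+tE[\![t]\!])$ with eigenvalue $c_k$ for every $k$. In the notation of (W2), $\cN_k$ is spanned by the $t_le_a$ with $p\mid l$ and $l+h_{j,a}\ge k$, where the $h_{j,a}$ are the weights of $T_x$. So $\cV$ has a basis $d_1,\dots,d_n$, where
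\[d_i=t_0e_a\ \text{ if }h_{j,a}=m_i,\qquad d_i=t_pe_a\ \text{ if }h_{j,a}=m_i-p.\]
We have $\cV_i=\langle d_i,\dots,d_n\rangle$. The vectors of the first kind are killed by $\theta$. Those of the second kind have eigenvalue $c$ and span $P$.

We now define $\ell\in\Hom_R(\cV,R)$ and $\xi\in\cV$.
\begin{itemize}
\item For the sign $+$, the module $\cV/P$ has rank one. Let $\ell:\cV\to R$ be a surjection with kernel $P$. Since $c-\theta$ kills $P$, we can write $c-\theta=\ell(\cdot)\xi$.
\item For the sign $-$, the module $P$ has rank one. Let $\xi$ be a basis of it. Since $\theta(\cV)\subset P$, we can write $\theta=\ell(\cdot)\xi$.
\end{itemize}
Put $\ell_i=\ell(b_i)$ and write $\xi=\sum\xi_ib_i$. At a point $x$ of type $h^\pm(s')$, the endomorphism $\ell(\cdot)\xi$ is $c$ times the projection onto $d_{s'}$ along the other $d_i$. Therefore
\[\ell_i(x)=0\ \ (i>s'),\qquad\xi_i(x)=0\ \ (i<s'),\qquad\ell_{s'}(x)\xi_{s'}(x)=c,\]
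the last equality by taking traces. Note that $p/c$ is a unit. Put
\[(y,z)=(\ell_s,\,p\xi_s/c)\ \text{ for the sign }+,\qquad(y,z)=(\xi_s,\,p\ell_s/c)\ \text{ for the sign }-.\]
This gives (1), (2), and the first part of (3).

It remains to compute $\alpha_j$. Specialize at a point of type $h$. We have $\Lambda/q\Lambda=\cL_0/\cL_1$, and $\Fil^k$ is the image of $\cL_0\cap\cN_k$. For $k<m_1$ we have $\cL_1\subset\cN_{k+1}$, so $\gr^k$ embeds in $\cN_k/\cN_{k+1}$ and is torsion-free. For $k\ge m_1$ we obtain the filtration of $\cV/P$ by the images of the $\cV_i$.

For the sign $+$, this is the filtration of $\cO$ by the ideals $(\ell_i,\dots,\ell_s)$ for $i\le s$, followed by $0$. Its total torsion has the length of $\cO/\ell_s$. For the sign $-$, we have $\xi\in\cV_s$ and $\xi_s\ne0$. So the $s$th graded piece is $\cO/\xi_s$, and the others are free.
\end{proof}

\begin{remark}
It follows that $0\le\alpha_j\le1$. For the sign $+$, the proof shows that $\Fil^{h_1}=y\Fil^{m_1}$, where $\Fil^{m_1}$ is a direct summand of rank one. Thus, if $A$ is the matrix of $\varphi:N_{j-1}\to N_j[1/q]$, then $\alpha_j$ is the least valuation of an entry of $q^{h_1}A^{-1}$ at $q=0$. This applies to all $1$-deep upper alcove weights when $n=3$.
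\end{remark}

\subsection{Congruences with Fontaine--Laffaille weights}

This subsection is needed only for Theorem \ref{main2}. Let $K=\QQ_p$, and let $\rho$ be a crystalline lattice of $3$-deep Hodge type $h=h^+(n)$, so that $m_1=h_n+p$. Put $\overline N=N(\rho)/\varpi$. Then $\varphi$ identifies $\overline N/u\overline N$ with $\Lambda/(\varpi,q)\Lambda$, and $\Fil^{m_1}$ reduces to a line in this space. We say that $\rho$ has \emph{index $b$} if this line is the eigenline of $\theta$ on $\overline N/u\overline N$ with eigenvalue $h_b$. There is at most one such $b$.

\begin{prop}\label{FL}
Let $(R,T)$ be a family containing $\rho$. Let $R_1$ be the reduced $\cO$-flat quotient of $R$ given by the points of type $h$ or $h^\dn$, and let $R_2$ be the one given by the points of type $g^b$. Suppose that $R_2\ne0$. Then $\rho$ has index $b$, and the element $z\in R_1$ constructed in Proposition \ref{yz} vanishes in $\overline R=(R_1\otimes_RR_2)/p$.
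\end{prop}
\begin{proof}
Proposition \ref{free} applies to $R_1$ and $R_2$. By base change we get free $\overline R[\![u]\!]$-lattices $N'$ and $N''$, respectively, in the \'etale module of $T\otimes_R\overline R$. Let $\Lambda'$ and $\Lambda''$ be their Frobenius pullbacks. View $\overline R$ as a $k_E$-algebra, and define admissibility using $h$ and the integer $a=h_n-1$. Since $h_1-h_n\le2p-4$, Lemma \ref{maximal} shows that $\overline N$ is maximal. So is $N'$, being an iterated extension of copies of $\overline N$.

The module $N''/uN''$ is the sum of its generalized $\theta$-eigenspaces, each free of rank one over $\overline R$. Let $\fN\subset N''$ be the kernel of the projection to the one with eigenvalue $h_b+1$. Then $\fN$ is $\theta$-stable. The eigenvalues of $\theta$ on $\fN/uN''$ are the $h_i$ with $i\ne b$, and the eigenvalue on $uN''/u\fN$ is $h_b$. Moreover $\varphi^*\fN\subset u^{h_n}N''\subset u^{h_n-1}\fN$. So $\fN$ is admissible, and $\fN\subset N'$. The determinant of $\varphi$ on $\fN$, taken over $k_E[\![u]\!]$, has valuation
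\[\Bigl(\sum_ig^b_i+p-1\Bigr)\dim_{k_E}\overline R=\Bigl(\sum_ih_i\Bigr)\dim_{k_E}\overline R.\]
This is also its valuation on $N'$. As in the proof of (\ref{same}), we conclude that $\fN=N'$.

On $u^kN''/u^kN'$ the only eigenvalue of $\theta$ is $h_b+1-k$, which is nonzero for $k\equiv m_1\pmod p$. Hence $N'$ and $N''$ give the same modules $\cN_{m_1}$ and $\cN_{m_1+p}$. The weights in $g^b$ lie in $[m_1-p,m_1-1]$, so $u^p\Lambda''\subset u^{m_1}N''\subset u\Lambda''$. Therefore
\[\cN_{m_1}=(u^p\Lambda'')^\circ,\qquad\cN_{m_1+p}=(u^{2p}\Lambda'')^\circ.\]
Thus $\theta=c$ on $\cV\otimes\overline R$. Since $\ell$ is surjective, $\xi$ and $z$ vanish over $\overline R$.

Finally, $\Fil^{m_1}$ reduces to the image of $\cN_{m_1}$ in $\Lambda'/u\Lambda'$ at the closed point. This is the image of $u^p\Lambda''=\varphi^*(uN'')$. It corresponds to $uN''/uN'$, on which $\theta$ has eigenvalue $h_b$. So $\rho$ has index $b$.
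\end{proof}

\section{Lattices in cohomology}\label{sec:global}

\subsection{Automorphic forms and Hecke algebras}\label{aut}

Let $U^S\subset\UU(\mathbf A_{F^+}^{\infty,S})$ be a compact open subgroup. Let $\mathcal W$ be a $U^S$-stable $\cO$-lattice in the tensor product of a finite-dimensional smooth representation of $U^S$ and an algebraic representation of $\prod_{v|p,\,v\notin S}\UU(F_v^+)$. We define $\Hh$ to be the space of continuous functions
\[\phi:\UU(F^+)\backslash\UU(\mathbf A_{F^+}^\infty)\to\mathcal W\]
such that $\phi(gk)=k^{-1}\phi(g)$ for $k\in U^S$.

Let $\TT$ be the polynomial $\cO$-algebra on the usual Hecke operators $T_w^{(i)}$, $1\le i\le n$. Here $w$ runs over the places of $F$ that are split over $F^+$ and lie outside a sufficiently large finite set. A Galois representation is \emph{attached} to an eigensystem if its characteristic polynomial at each geometric Frobenius $\mathrm{Frob}_w$ is the image of
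\[\sum_{i=0}^n(-1)^i(\mathbf Nw)^{i(i-1)/2}T_w^{(i)}X^{n-i},\qquad T_w^{(0)}=1.\]
Let $x_0:\TT\to\cO$ be the eigensystem to which $r$ is attached, $\lambda$ its kernel, and $\fm=(\lambda,\varpi)$.

For any $\bh'$, the space $\Hom_\cK(V(\bh'),\Hh\otimes E)$ is a finite-dimensional space of algebraic automorphic forms of level $U^S\cK$, on which $\TT$ acts semisimply. Our only automorphic input is the following theorem (see \cite[Theorem 2.3]{Gue}).
\begin{itemize}
\item[{\bf(LG)}] Every eigensystem in this space has an attached semisimple representation $r':G_F\to\GL_n(\overline\QQ_p)$. It satisfies $r'^c\cong r'^\vee\epsilon^{1-n}$, and it is crystalline of Hodge--Tate weights $\bh'$ at the places $\tv$, $v\in S$.
\end{itemize}

Shrinking $U^S$ embeds $\Hh$ as a saturated submodule of the new space, so it does not change $\iota^{-1}(\Hh)$. We may thus assume that the level is \emph{small}, meaning that $\UU(F^+)\cap gU^S\cK g^{-1}$ is trivial for all $g$. Then $\Hh$ is a finite direct sum of copies of $C(\cK,\cO)$ as a $\cK$-representation. With $\vee$ denoting the Pontryagin dual, the functor
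\[M(X)=\bigl(\Hom_\cK(X,\Hh\otimes_\cO E/\cO)^\vee\bigr)_\fm\]
is therefore covariant and exact on finite $\cO$-modules with continuous $\cK$-action. If $X$ is a lattice, then $M(X)$ is the $\cO$-dual of $\Hom_\cK(X,\Hh)_\fm$.

Given finitely many weights $\bh'$, including $\bh$, let $R$ be the image of $\TT$ in the endomorphisms of $\bigoplus_{\bh'}M(X_{\bh'})$, where $X_{\bh'}\subset V(\bh')$ is any lattice. This is a reduced finite flat local $\cO$-algebra. Since $\iota\ne0$, $x_0$ is one of its points. After enlarging $E$, all its points are $\cO$-valued. By {\bf(LG)}, the Chebotarev density theorem, and Carayol's theorem \cite{Car}, there is a free $R$-module $T$ of rank $n$ with a $G_F$-action that interpolates the attached representations. We have $T_{x_0}\cong r$. This is the only use of the absolute irreducibility of $\overline r$.

The map $\iota$ defines a nonzero functional $\mu$ on $M(X_\bh)[1/p]$, on which $\TT$ acts through $x_0$. For any lattice $X\subset V(\bh)$ and any $a\in E$,
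\begin{equation}\label{crit}
aX\subset\iota^{-1}(\Hh)\iff a\,\mu(M(X))\subset\cO.
\end{equation}

\subsection{The case of $p$-restricted weights}

We keep the hypotheses of Theorem \ref{main}. For $j\in\cJ_0$, let $\bh^{\dn j}$ and $\bh^{\up j}$ be obtained from $\bh$ by replacing $h_j$ with $h_j^\dn$ and $h_j^\up$, respectively. Form $(R,T)$ using $\bh$ and all these weights. By Lemma \ref{chain}, the restriction of $T$ to each $G_{F_{\tv}}$ satisfies the hypotheses of Proposition \ref{free}. So Proposition \ref{yz} gives elements $y_j,z_j\in R$ for $j\in\cJ_0$, which we lift to $\TT$.

\begin{thm}\label{key}
For $J\subset\cJ_0$ and $j\in\cJ_0\setminus J$, we have
\[M(W_J)=y_jM(W_{J\cup\{j\}}),\qquad pM(W_{J\cup\{j\}})=z_jM(W_J).\]
\end{thm}
\begin{proof}
Put $J'=J\cup\{j\}$. By {\bf(LG)} and semisimplicity, $y_j$ kills $M(X)$ for every lattice $X$ in $V(\bh^{\dn j})$, and $z_j$ kills $M(X)$ for every lattice $X$ in $V(\bh^{\up j})$. Likewise $y_jz_j=p$ on $M(X)$ for every lattice $X$ in $V(\bh)$.

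By Proposition \ref{jantzen}, $W_{J'}/W_J$ is a quotient of a lattice in $V(\bh^{\dn j})$, and $W_J/pW_{J'}$ is a quotient of a lattice in $V(\bh^{\up j})$. Exactness of $M$ gives
\[y_jM(W_{J'})\subset M(W_J),\qquad z_jM(W_J)\subset pM(W_{J'}).\]
Multiplying the second inclusion by $y_j$ and cancelling $p$ gives the reverse of the first. Multiplying the resulting equality by $z_j$ gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Scale $\iota$ so that $\mu(M(W_\emptyset))=\cO$. Put $\alpha_J=\sum_{j\in J}\alpha_j$. By Theorem \ref{key} and Proposition \ref{yz}(3), we have $\mu(M(W_J))=p^{-\alpha_J}\cO$. By (\ref{crit}), Lemma \ref{sum}, and Proposition \ref{cosocle},
\[\iota^{-1}(\Hh)=\sum_{J\subset\cJ_0}p^{\alpha_J}W_J=\bigotimes_{j\in\cJ}\bigl(W^0(h_j)+p^{\alpha_j}W(h_j)\bigr).\qedhere\]
\end{proof}

\begin{corr}\label{weights}
Keep the hypotheses of Theorem \ref{main}. Assume that a nonzero $\iota$ exists and that the level is small. Put $\overline\pi=(\Hh/\varpi)[\fm]$. Then $d=\dim\Hom_\cK(W_J,\overline\pi)$ is positive and independent of $J$. The space $\Hom_\cK(\sigma_J,\overline\pi)$ has dimension $d$ if $\alpha_j>0$ for all $j\in J$ and $\alpha_j<1$ for all $j\in\cJ_0\setminus J$. Otherwise it is zero.
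\end{corr}
\begin{proof}
The space $\Hom_\cK(X,\overline\pi)$ is dual to $M(X)/\fm$. By Theorem \ref{key}, the $M(W_J)$ are isomorphic nonzero $R$-modules. By the same theorem and exactness, $M(\sigma_J)$ is the quotient of $M(W_J)$ by $\varpi$, the $y_j$ with $j\in J$, and the $z_j$ with $j\in\cJ_0\setminus J$. Since $R$ is local, $y_j$ is a nonunit exactly when $\alpha_j>0$, and $z_j$ is a nonunit exactly when $\alpha_j<1$.
\end{proof}

\subsection{The case of weights that are not $p$-restricted}

\begin{thm}\label{formula}
Keep the hypotheses of Theorem \ref{main2}, let $\iota$ be nonzero, and suppose that $h_1-h_2>p$. Put $\alpha=\alpha(\rho)$. If $\alpha=1$, then $\iota^{-1}(\Hh)$ is homothetic to $W^0(h)$. If $\alpha<1$, then $\rho$ has an index $a$, and $\iota^{-1}(\Hh)$ is homothetic to
\[p^{1-\alpha}W^{(a)}+\sum_{b\ne a}W^{(b)}.\]
\end{thm}
\begin{proof}
Write $W=W(h)$ and $W^0=W^0(h)$. Form $(R,T)$ using the weights $h$, $h^\dn$, and $g^1,\dots,g^n$. Let $y,z\in R_1$ be as in Propositions \ref{yz} and \ref{FL}, and lift them to $\TT$. As in Theorem \ref{key}, we have $yM(W)\subset M(W^0)$.

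The quotient $M(W^0)/pM(W)$ is the direct sum of the modules $M_b=M(W^{(b)}/pW)$. Now $W^{(b)}/pW$ is killed by $p$, and it is a subquotient both of a lattice in $V(h)$ and of a lattice in $V(g^b)$. So if $M_b\ne0$, it is a module over the ring $\overline R$ of Proposition \ref{FL}. In that case $z$ kills $M_b$ and $\rho$ has index $b$. Hence $zM(W^0)\subset pM(W)$. As before, we deduce that
\[M(W^0)=yM(W),\qquad pM(W)=zM(W^0).\]

Scale $\iota$ so that $\mu(M(pW))=\cO$. Then $\mu(M(W^0))=p^{\alpha-1}\cO$. If $\alpha=1$, then $z$ is a unit of $R_1$, and $M(W^{(b)})=M(pW)$ for all $b$. If $\alpha<1$, then some $M_a$ is nonzero, so $\rho$ has index $a$ and $M_b=0$ for $b\ne a$. Thus $M(W^{(a)})=M(W^0)$, and $M(W^{(b)})=M(pW)$ for $b\ne a$. In both cases the formula follows from (\ref{crit}), Lemma \ref{sum}, and Proposition \ref{cosocle2}, since every $W^{(b)}$ contains $pW$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
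We have $h_2-h_n<p$ or $h_1-h_{n-1}<p$. Replacing $\tv$ by its conjugate replaces $\rho$ by $\rho^\vee\epsilon^{1-n}$ and composes the identification with $\GL_n(\QQ_p)$ with the inverse transpose. So we may assume that $h_2-h_n<p$. If $h_1-h_2<p$, then $h$ satisfies {\bf(H)} and Theorem \ref{main} applies. Otherwise Theorem \ref{formula} applies.
\end{proof}

\end{document}
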